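\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}

\title[Uniform convergence of the ASEP flow to the KPZ flow]{Uniform convergence of the ASEP flow to the KPZ flow, with the optimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Under the basic coupling, the weakly asymmetric simple exclusion process is a random flow acting on all height functions at once. We build a white noise from its Poisson clocks and compare this flow with the flow of the KPZ equation. With high probability their Hopf-Cole transforms differ by at most $\e^{1/4-\kappa}$ times the heat evolution of the data, plus a Gaussian tail term. The bound holds simultaneously for all starting times and all initial data. No coupling achieves a larger exponent than $1/4$. Convergence to the KPZ sheet follows as a special case.
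\end{abstract}

\maketitle

\section{Introduction and context}

In the asymmetric simple exclusion process (ASEP), particles on $\Z$ perform biased nearest-neighbor random walks, with at most one particle per site. Bertini and Giacomin \cite{BG97} proved that when the bias is of order $\e^{1/2}$ and the data are near stationarity, the diffusively rescaled height function converges to the Hopf-Cole solution of the KPZ equation. That solution is the logarithm of the solution of
\begin{equation}\label{SHE}\tag{SHE}
\partial_t Z=\tfrac12\partial_x^2Z+Z\xi ,
\end{equation}
where $\xi$ is space-time white noise. Step initial data were treated in \cite{ACQ11}.

Both models can be run from many initial data with the same randomness. For ASEP one uses the same Poisson clocks, which is the \emph{basic coupling}. Parekh \cite{Par21} showed that finitely many basically coupled height functions converge jointly to KPZ solutions with a common noise. His data must be tight in a H\"older space with sublinear growth, and his argument gives no rate. He asked whether the convergence can be made uniform over compact sets of such data \cite[Subsection 3.5]{Par21}. We prove that it is uniform over \emph{all} data, and we find the exponent in the rate.

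Put $\lambda=\sqrt\e$. A \emph{profile} is a continuous function $f:\R\to(0,\infty)$ such that $\log f$ is affine with slope $\pm1/\lambda$ on each edge $[y,y+\e]$, $y\in\e\Z$. Thus $\log f$ is a rescaled height function, and the rising edges are the particles. Each site $y\in\e\Z$ carries two Poisson clocks $N_y^\pm$ with rates $\gamma_\pm=\frac12\e^{-2}e^{\mp\lambda}$. When $N_y^+$ rings and $y$ is a valley (a local minimum), $f(y)$ is multiplied by $e^{2\lambda}$. When $N_y^-$ rings and $y$ is a peak, $f(y)$ is multiplied by $e^{-2\lambda}$. In addition the whole profile grows at the exponential rate $\nu=\e^{-2}(\cosh\lambda-1)$, which is the usual height renormalization. Write $\Phi_{s,t}f$ for the profile at time $t$ obtained from $f$ at time $s$. The rates in \cite{BG97,Par21} agree with these after a deterministic reparametrization of $\e$ and of time.

Let $Z_{s,t}f$ be the solution of \eqref{SHE} started from $f$ at time $s$. Let $P_t$ be the heat semigroup, with kernel $g_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$, and set
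$$M_\sigma f(x)=\sup_{y\in\R}e^{-(x-y)^2/2\sigma}f(y),\qquad M_0f=f .$$
All of these are finite for every profile.

\begin{thm}\label{main}
For each $\e$ there is a coupling of the clocks with a white noise $\xi$ such that the following holds. Let $T,A,\kappa>0$ and let $\e$ be small enough. With probability at least $1-\e^A$,
\begin{equation}\label{maineq}
|\Phi_{s,t}f(x)-Z_{s,t}f(x)|\le \e^{1/4-\kappa}\,P_{t-s}f(x)+\e^A\,M_{(1+\kappa)(t-s)}f(x)
\end{equation}
simultaneously for all profiles $f$, all $0\le s\le t\le T$ and all $|x|\le\e^{-1}$.
\end{thm}

Nothing is assumed about $f$. It may even be chosen after looking at the clocks. The last term in \eqref{maineq} cannot be dropped. Indeed $f(y)=e^{y/\lambda}$ has no peaks or valleys, so $\Phi_{0,1}f$ is deterministic, whereas by shear invariance $Z_{0,1}f(0)/P_1f(0)$ has a nondegenerate law that does not depend on $\e$. For the data of usual interest this term is harmless.

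\begin{cor}\label{cor}
In the setting of Theorem \ref{main} the following hold.
\begin{enumerate}
\item[(a)] \textup{(Heights.)} Fix $b>0$. With probability at least $1-\e^A$,
$$|\log\Phi_{s,t}f(x)-\log Z_{s,t}f(x)|\le\e^{1/4-\kappa}$$
for all $f,s,t,x$ as in the theorem such that $M_{(1+\kappa)(t-s)}f(x)\le\e^{-b}P_{t-s}f(x)$. This includes all $|x|\le b$ and all profiles with $|\log f(y)|\le b(1+|y|)$.
\item[(b)] \textup{(KPZ sheet.)} Let $\omega_y(z)=e^{-|z-y|/\lambda}$, $y\in\e\Z$, be the step profile, and let $Z(s,y;t,x)$ be the fundamental solution of \eqref{SHE}. Then
$$\e^{-1/4+\kappa}\big|(2\lambda)^{-1}\Phi_{s,t}\omega_y(x)-Z(s,y;t,x)\big|\to0$$
in probability, uniformly for $(s,y,t,x)$ in compact subsets of $\{0\le s<t\}$.
\item[(c)] \textup{(Joint convergence.)} Let $f^1_\e,\dots,f^k_\e$ be random profiles independent of the clocks. Suppose that they converge jointly in law, in the vague topology, to measures $\mu^i$, and that $\int e^{-y^2/2\sigma}f_\e^i(y)dy$ is tight for some $\sigma>T$. Then $(\Phi_{0,t}f^i_\e(x))_i$ converges in law to $(Z_{0,t}\mu^i(x))_i$, locally uniformly on $(0,T]\times\R$. Here a single noise, independent of the $\mu^i$, drives all the limits. If the data converge locally uniformly, the convergence holds on $[0,T]\times\R$.
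\end{enumerate}
\end{cor}

Part (c) contains the main theorem of \cite{Par21}, and part (a) gives the uniformity asked for there. Our second theorem shows that the exponent is optimal, already for four near-stationary profiles at a single space-time point.

\begin{thm}\label{lower}
There are random profiles $f^1,\dots,f^4$, independent of the clocks and admissible in the sense of \cite{Par21}, with the following property. For every coupling with a white noise, the error $\mathrm{Err}=\max_i|\Phi_{0,1}f^i(0)-Z_{0,1}f^i(0)|$ satisfies
$$\|\mathrm{Err}\|_{L^2}\ge c\,\e^{1/4}(\log\e^{-1})^{-1/2},\qquad \PP(\mathrm{Err}\ge\e^{1/4+\kappa})\ge\e^\kappa$$
for each $\kappa>0$ and all small $\e$. Consequently Theorem \ref{main} is false if $1/4$ is replaced by a larger number.
\end{thm}

Let us mention other related work. Quastel and Remenik \cite{QR11} used the basic coupling of step and stationary data in the weakly asymmetric regime. At fixed asymmetry, Aggarwal, Corwin and Hegde \cite{ACH24a,ACH24b} proved that basically coupled ASEPs converge to the directed landscape and to coupled KPZ fixed points. Corollary \ref{cor}(b) is the weakly asymmetric counterpart of their first result. Huang, Matetski and Weber \cite{HMW25} gave a proof of the Bertini-Giacomin theorem on the circle by regularity structures. Gerencs\'er, Hsu and Steele \cite{GHS26} found the sharp strong rate, $1/2$ in a negative H\"older norm, for approximating KPZ by mollifying the noise, and left discrete approximations for future work. We are not aware of an earlier rate for ASEP, even for one initial condition.

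The proof has to overcome three difficulties. The first is that different profiles respond to different clocks. We bound the number of disagreements by comparing every profile with a step profile. This rests on the classical fact that the basic coupling creates no new sign changes among discrepancies \cite{Lig76}. The second, pointed out in \cite{Par21}, is that no discrete noise is singled out by the model. We attach clocks to the $i$-th peak and the $i$-th valley of one stationary solution, instead of to sites. The relabelled clocks are exactly independent Poisson processes, and can be coupled with white noise by \cite{KMT75}. The third is that a unit interval carries exponentially many profiles. Here we use monotonicity to bracket profiles, as in the theory of empirical processes \cite{VW96}, and an induction on time scales to keep the number of brackets small. The G\"artner transform \cite{Gar88} and the moment method for its martingale equation come from \cite{BG97}.

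\medskip
\noindent\textbf{Outline:} Section 2 concerns the continuum flow only, and shows that its range has small entropy. Section 3 proves the theorems. Subsection 3.1 collects basic properties of the coupling, Subsection 3.2 counts discrepancies, and Subsection 3.3 constructs the noise. Subsection 3.4 treats one profile, Subsection 3.5 treats all profiles for short times, and Subsection 3.6 completes the proofs of Theorem \ref{main} and Corollary \ref{cor}. Subsection 3.7 proves Theorem \ref{lower}, and Subsection 3.8 lists some open problems.

\section{A result about the range of the continuum flow}

Throughout we fix $T,A\ge1$ and $\kappa\in(0,1/4)$, which loses no generality, and take $\e$ small. We use a parameter $\theta\in(0,1/100)$, to be chosen in Subsection 3.6, and set
$$n=\e^{-\theta},\qquad R=n^{2/3},\qquad t_*=n^{-24},\qquad \beta=1+\kappa/4 .$$
Constants $c,C$ may depend on $T,A,\kappa,\theta$. \emph{With high probability} means with probability $1-O(\e^{A+1})$. A quantity is \emph{negligible} if it is smaller than every power of $\e$; for instance $\e^{-C}e^{-cR^2}$ is negligible. We write $\|\cdot\|_p$ for the $L^p(\PP)$ norm.

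Write $Z(s,y;t,x)=g_{t-s}(x-y)\bar Z(s,y;t,x)$ and $Z_{s,t}f(x)=\int Z(s,y;t,x)f(y)dy$. We use the following facts from \cite[Sections 2 and 3]{AJRS22}.
\begin{enumerate}
\item[(Z1)] $\bar Z$ is continuous and strictly positive on $\{s\le t\}$, has mean one, and $\bar Z(s,\cdot;t,\cdot)$ depends only on the noise in $[s,t]$. Almost surely $Z_{r,t}Z_{s,r}=Z_{s,t}$ for all $s\le r\le t$. For bounded $f$ independent of the noise after time $s$, $Z_{s,\cdot}f$ is the mild solution of \eqref{SHE}.
\item[(Z2)] For every $p$ we have $\|\bar Z-1\|_p\le C_p(t-s)^{1/4}$ and $\|1/\bar Z\|_p\le C_p$, uniformly in $x,y$ and $0\le t-s\le T$. (The first bound is hypercontractivity applied to the chaos series.)
\item[(Z3)] For some $\alpha>0$, the $\alpha$-H\"older seminorm of $\bar Z$ on $\{0\le s\le t\le T,\ |x|,|y|\le\ell\}$ has mean at most $C\ell^C$, for $\ell\ge1$. On compact subsets of $\{s<t\}$, $\bar Z$ is almost surely uniformly H\"older in $y$ of every order below $1/2$.
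\end{enumerate}

\begin{lem}\label{kernel}
Let $\Gamma=((2+|x|+|y|)/\e)^{\theta/10}$. With high probability, for all $0\le s\le t\le T$ and all $x,y$,
$$|\bar Z(s,y;t,x)-1|\le\Gamma\,(t-s+\e^2)^{1/4},\qquad \bar Z(s,y;t,x)\ge1/\Gamma .$$
\end{lem}

\begin{proof}
Consider the points with $2+|x|+|y|\in[\ell,2\ell)$, where $\ell$ is a power of two. By (Z3), the H\"older seminorm there is at most $(\ell/\e)^C$ outside an event of probability $(\e/\ell)^{A+1}$. Take a net of $(\ell/\e)^{C'}$ points, of mesh less than $\e^2$, so fine that $\bar Z$ is then always within $\e/\ell$ of its value at the nearest net point. By (Z2) with $p$ large, both bounds hold at all net points with $\Gamma/8$ in place of $\Gamma$, outside an event of probability $(\e/\ell)^{A+1}$. Now sum over $\ell$.
\end{proof}

Call this event $\Omega_1$. Integration against the heat kernel gives three consequences on $\Omega_1$. For $\phi\ge0$ and all $x$,
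\begin{equation}\label{growthZ}
Z_{s,t}\phi(x)\le C\e^{-1}(2+|x|)\,M_{\beta(t-s)}\phi(x).
\end{equation}
For $|x|\le4/\e$,
\begin{equation}\label{nearP}
|Z_{s,t}\phi(x)-P_{t-s}\phi(x)|\le n^{1/2}(t-s+\e^2)^{1/4}\sup|\phi| .
\end{equation}
Finally, if $|x|\le 4/\e$ and $t-s\le L^2\le1$, then
\begin{equation}\label{tail}
|\phi(y)|\le\e^{-C}e^{(y-x)^2/4L^2}\,1_{\{|y-x|\ge cRL\}}\quad\Longrightarrow\quad Z_{s,t}\phi(x)\text{ is negligible}.
\end{equation}

We will localize with the following classes of functions.

\begin{defn}
$\U(x,L)$ is the set of measurable $u\ge0$ such that $u\le1$ on $[x-RL,x+RL]$ and $u(y)\le e^{(y-x)^2/32L^2}$ for all $y$. We also put $J(x,L)=[x-RL/2,x+RL/2]$.
\end{defn}

Note that $\U(x,L)\subset\U(x,L')$ for $L'\le L$. Also $\U(x,L)\subset\U(z,L')$ for $L'\le L/2$ and $z\in J(x,L)$, because $|y-z|\ge|y-x|/2$ when $|y-x|>RL$.

Let $u\in\U(x,L)$ with $|x|\le3/\e$ and $t-s\le L^2\le t_*$. Then $M_{\beta(t-s)}u(z)\le e^{(z-x)^2/28L^2}$. Hence on $\Omega_1$, by \eqref{growthZ}--\eqref{tail},
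\begin{equation}\label{envelope}
Z_{s,t}u\le2\ \text{ on }J(x,L),\qquad Z_{s,t}u(z)\le e^{(z-x)^2/8L^2}\ \text{ off }J(x,L).
\end{equation}

The result of this section says that the image of $\U(x,L)$ can be covered very accurately by few balls. The idea is the familiar one that covering numbers are submultiplicative under composition of linear maps.

\begin{prop}\label{cover}
Let $0\le s<t\le T$, $|x|\le3/\e$ and $t-s\le L^2\le\min\{t_*,n^{1/10}(t-s)\}$. There is a list of at most $\exp(n^{4/5})$ random continuous functions on $J(x,L)$, measurable with respect to the noise in $[s,t]$, with the following property. On $\Omega_1$, for every $u\in\U(x,L)$, the function $Z_{s,t}u$ is uniformly within $\e$ of a member of the list on $J(x,L)$.
\end{prop}

\begin{proof}
Let $k=\lceil21/\theta\rceil$ and $\eta=n^{-1/20}$. Cut $[s,t]$ at equally spaced times $s=s_0<\dots<s_k=t$. Let $J_i=\{y:|y-x|\le(1-i/2k)RL\}$, so that $J_k=J(x,L)$. Let $T_i$ map a function on $J_{i-1}$, extended by zero, to the restriction to $J_i$ of its image under $Z_{s_{i-1},s_i}$. Put $\phi_0=u1_{J_0}$. By \eqref{tail}, replacing $u$ by $\phi_0$ has a negligible effect on $J_k$. The same is true of each later truncation, since $Z_{s,s_i}\phi_0$ grows at most linearly by \eqref{growthZ}, and each $T_i$ has norm at most $2$ by \eqref{nearP}. So $Z_{s,t}u-T_k\cdots T_1\phi_0$ is negligible on $J_k$.

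If $|\phi|\le1$, then by \eqref{nearP} $T_i\phi$ is within $\eta$ of a function bounded by $1$ with Lipschitz constant $\sqrt{k/(t-s)}$. Such functions on $J_i$ have a deterministic $\eta$-net $\mathcal N_i$ with
$$\log|\mathcal N_i|\le C\eta^{-1}RL/\sqrt{t-s}\le Cn^{2/3+1/10}.$$
We can therefore write successively $T_i\phi_{i-1}=\psi_i+2\eta\phi_i$, with $\psi_i\in\mathcal N_i$ and $|\phi_i|\le1$. This gives
$$T_k\cdots T_1\phi_0=\sum_{i=1}^k(2\eta)^{i-1}T_k\cdots T_{i+1}\psi_i+(2\eta)^k\phi_k .$$
The last term is at most $\e/2$. Take as the list all the sums on the right, as $(\psi_i)$ ranges over $\prod_i\mathcal N_i$.
\end{proof}

\section{Proof of the main theorem}

\subsection{The basic coupling and some a priori bounds}

The maps $\Phi_{s,t}$ satisfy $\Phi_{r,t}\Phi_{s,r}=\Phi_{s,t}$ and commute with multiplication by positive constants. We set $\Phi_{s,t}0=0$. Let $\V_a$ consist of $0$ and the profiles with $f(0)\in ae^{2\lambda\Z}$. This class is closed under infima and under finite-valued suprema. Every profile can be moved into $\V_1$ by a factor in $[e^{-2\lambda},1]$, and $\Phi_{s,t}$ maps $\V_a$ into $\V_{ae^{\nu(t-s)}}$. The basic coupling is \emph{monotone}: if $f\le f'$ in $\V_a$, then $\Phi_{s,t}f\le\Phi_{s,t}f'$. It is also \emph{attractive}: it preserves the edgewise ordering of the slopes of $\log f$. We call the elements of $\e^2\Z_+$ \emph{grid times}.

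Let $\chi^+(u,y)$ and $\chi^-(u,y)$ be the indicators that $y$ is a valley, respectively a peak, of $u$. Let $a_\pm=e^{\pm2\lambda}-1$, and let $\tilde N^\pm_y$ be the compensated clocks. Let $Q_t$, with transition probabilities $q_t$, be the semigroup of the simple random walk on $\e\Z$ with jump rate $\e^{-2}$. The drift of $u(y)$, divided by $u(y)$, equals $\e^{-2}(e^\lambda-1)$ at a valley, $\e^{-2}(e^{-\lambda}-1)$ at a peak, and $\nu$ otherwise. In each case the drift is the generator of the walk applied to $u$. So $u_t=\Phi_{0,t}u$ satisfies G\"artner's equation
\begin{equation}\label{mild}
u_t(x)=Q_tu(x)+\sum_\pm a_\pm\sum_{y\in\e\Z}\int_0^tq_{t-r}(x-y)\,u_{r-}(y)\,\chi^\pm(u_{r-},y)\,d\tilde N_y^\pm(r)
\end{equation}
for $x\in\e\Z$, and likewise from any starting time.

We use the following consequence of \cite{KMT75}. A Poisson variable $\Pi$ of mean $\mu$ can be coupled with a standard Gaussian $G$ so that
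\begin{equation}\label{KMT}
\|\Pi-\mu-\sqrt\mu\,G\|_p\le C(p+\log(2+\mu))\qquad\text{for all }p\ge1 .
\end{equation}
We also use the standard local limit bounds $q_t\le C\e(t+\e^2)^{-1/2}$ and $|q_t-\e g_t|\le C\e^2/t$, the latter for $t\ge\e^2$.

\begin{lem}\label{walk}
Let $t\le T$ and $x\in\e\Z$.
\begin{enumerate}
\item[(a)] If $u\le1$ is a profile, then $|Q_tu(x)-P_tu(x)|\le C\lambda\log\e^{-1}$.
\item[(b)] If $\log v$ is $(2/\lambda)$-Lipschitz, then $Q_tv(x)\le\e^{-2}M_{(1+\kappa/8)t}v(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The walk is $\e$ times a difference of Poisson variables, and $u$ is $(1/\lambda)$-Lipschitz. Apply \eqref{KMT}.

(b) Let $t'=(1+\kappa/8)t$ and $z_0=3t'/\lambda$. For $0\le b\le3/\lambda$, Chernoff's bound gives
$$q_t(z)\le\exp\big(t\e^{-2}(\cosh b\e-1)-b|z|\big)\le e^{t'b^2/2-b|z|}.$$
Hence $q_t(z)\le e^{-z^2/2t'}$ for $|z|\le z_0$, and $q_t(z)\le e^{-z_0^2/2t'-3(|z|-z_0)/\lambda}$ for $|z|>z_0$. In the second range, $v(x+z)\le v(x\pm z_0)e^{2(|z|-z_0)/\lambda}$. Summing gives $Q_tv(x)\le C\e^{-3/2}M_{t'}v(x)$.
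\end{proof}

The next lemma is crude, but it holds for all profiles at once.

\begin{lem}\label{apriori}
With high probability the following hold for all profiles $u$ and all $0\le s\le t\le T$.
\begin{enumerate}
\item[(a)] If $t-s\le\e^{7/4}$ and $|x|\le4/\e$, then $|\Phi_{s,t}u(x)-Z_{s,t}u(x)|\le C\e^{1/4}u(x)$.
\item[(b)] For all $x$, $\ \Phi_{s,t}u(x)\le((2+|x|)/\e)^C\,M_{\beta(t-s)}u(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
With high probability, each site $y$ has at most $10\e^{-1/4}+2\log(2+|y|)$ rings in each subinterval of $[0,T]$ of length $\e^{7/4}$. Then for $t-s\le\e^{7/4}$ and all $y$,
\begin{equation}\label{rings}
|\log\Phi_{s,t}u(y)-\log u(y)|\le C\e^{1/4}+4\lambda\log(2+|y|).
\end{equation}
Since $\log u$ is $(1/\lambda)$-Lipschitz, Lemma \ref{kernel} gives $Z_{s,t}u(x)=u(x)(1+O(\e^{3/8}))$ for $|x|\le4/\e$. This proves (a).

For (b), first fix grid times $s<t$ and a site $x$, and put $\sigma=(1+\kappa/8)(t-s)$. Let $G$ be the largest element of $\V_1$ below $e^{(\cdot-x)^2/2\sigma}$. By scaling and monotonicity, $\Phi_{s,t}u(x)\le2M_\sigma u(x)\,\Phi_{s,t}G(x)$ for every profile $u$. By \eqref{mild} and Lemma \ref{walk}(b), $\E\Phi_{s,t}G(x)\le\e^{-2}$. Markov's inequality and a union bound give (b) at all grid times and sites, with $1+\kappa/8$ in place of $\beta$. Real $x$ cost a factor $e^{2\lambda}$. By \eqref{rings}, real times cost factors $2(2+|x|)$ at the end and $2(2+|y|)$ at the start. The latter is absorbed by passing to $\beta$, since $2+|y|\le(2+|x|)(1+|x-y|)$.
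\end{proof}

Let $\Omega_2\subset\Omega_1$ be an event of high probability on which Lemma \ref{apriori} holds.

We will work with moments of order $n$ and $n^2$. This has two convenient features. The maximum of $\e^{-C}$ random variables costs only a constant factor in $L^p$ for $p\ge n/2$. Also, the indicator of an event of probability at most $\e^{-C}e^{-cn^2}$ has negligible $L^n$ norm. We write $a\lesssim b$ if $a\le Cn^Kb$ for an \emph{absolute} exponent $K$, and we set
$$d=n\lambda .$$

Let $X=\sum_\iota a_\iota\int H_\iota\,d\tilde N_\iota$ be an integral of predictable processes against independent compensated clocks, over a time interval of length at most one. Suppose that the rates are at most $\e^{-2}$ and that $|a_\iota|\le3\lambda$. Then for $p\ge n$,
\begin{equation}\label{BDG}
\|X\|_p\le Cp^2\Big(\e^{-1}\int\Big\|\sum_\iota H_\iota(r)^2\Big\|_{p/2}dr\Big)^{1/2}+Cp^2\lambda\sup_r\Big\|\sum_\iota|H_\iota(r)|\Big\|_p .
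\end{equation}
Indeed, Burkholder's inequality \cite{Bur73}, applied to $X$ and to $[X]-\langle X\rangle$, gives $\|X\|_p\le Cp^2(\|\langle X\rangle^{1/2}\|_p+\|\sup|\Delta X|\|_p)$. Moreover $\E\sup|\Delta X|^p\le(3\lambda)^p\e^{-2}\int\E\sum_\iota|H_\iota|^pdr$, and $\e^{-2/p}\le C$.

\begin{lem}\label{moments}
Let $u\le1$ be a random profile independent of the clocks after time $s$, and let $u_r=\Phi_{s,s+r}u$. For $0<r\le t_*$, $(r-\e^2)_+\le r'\le r$ and $|y-y'|\le10d$,
$$\|u_r(y)\|_{n^2}\le3,\qquad\|u_r(y)-u_{r'}(y')\|_{n^2}\lesssim(d/\sqrt r)^{1/2}.$$
\end{lem}

\begin{proof}
It suffices to treat sites, since moving by $\e$ changes a profile by a factor at most $e^{\lambda}$. The supremum $S$ of $\|u_r(y)\|_{n^2}$ over sites and $r\le t_*$ is finite, because Poisson variables have exponential moments. Since $\e^{-1}\sum_yq_r(y)^2\le Cr^{-1/2}$, \eqref{mild} and \eqref{BDG} give $S\le1+Cn^4(t_*^{1/4}+\lambda)S$. So $S\le2$.

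For the spatial increment, Lemma \ref{walk}(a) gives $|Q_ru(y)-Q_ru(y')|\le C\min\{1,d/\sqrt r\}$. By Plancherel's identity,
$$\e^{-1}\int_0^\infty\sum_z\big(q_r(y-z)-q_r(y'-z)\big)^2dr=|y-y'|,$$
so the martingale term in \eqref{mild} contributes $\lesssim d^{1/2}$. Finally, $|\log u_r(y)-\log u_{r'}(y)|\le2\lambda(1+\Pi)$, where $\Pi$ counts the rings at $y$ between the two times. It is Poisson with mean at most $2$ and is independent of $u_{r'}$. So the time increment is $\lesssim\lambda$.
\end{proof}

\subsection{Counting discrepancies}

An edge is a \emph{discrepancy} of two profiles if it rises in one and falls in the other. A step profile can be compared with every other profile in the following way.

\begin{lem}\label{sturm}
Let $v$ be any profile and $z$ a site, and put $\psi=\log(\Phi_{s,t}\omega_z/\Phi_{s,t}v)$. For any interval $Y$, at most $4+|Y|/\lambda$ discrepancies of $\Phi_{s,t}\omega_z$ and $\Phi_{s,t}v$ have an endpoint $y$ with $\psi(y)\in Y$.
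\end{lem}

\begin{proof}
The increments of $\psi$ along edges lie in $\{0,\pm2\lambda\}$, and they are nonzero exactly at discrepancies. Initially no negative increment lies to the left of a positive one. A ring sorts the same two adjacent edges in both profiles. If those two increments had opposite signs, both become zero. Otherwise they are unchanged, or a nonzero increment trades places with a zero. So the property persists. Hence $\psi$ crosses each gap between consecutive levels at most twice, and at most $2+|Y|/2\lambda$ gaps touch a level in $Y$.
\end{proof}

Let $\bar u_0$ be the profile with $\bar u_0(0)=1$ and i.i.d.\ fair slopes, independent of the clocks, and let $\bar u_t=\Phi_{0,t}\bar u_0$. Its slopes are i.i.d.\ and fair at every time. We now show that all solutions use nearly the same clocks as $\bar u$.

\begin{prop}\label{disc}
In the setting of Lemma \ref{moments}, let $D_r$ be the set of sites $y$ such that $\chi^\pm(u_r,y)\ne\chi^\pm(\bar u_{s+r},y)$ for some sign. If $r\le t_*$ and $I$ is an interval of length $\sqrt{r\vee\e}$, then
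$$\Big\|\sum_{y\in I\cap D_r}u_r(y)^2\Big\|_{n/2}\le Cn/\lambda .$$
\end{prop}

\begin{proof}
If $r\le\e$, then $I$ contains at most $2/\lambda$ sites and Lemma \ref{moments} suffices. Let $r>\e$. Pick a site $z\in I$ and put $w_r=\Phi_{s,s+r}\omega_z$. We first show that $w_r$ is of constant order of magnitude on $I$.

The local limit bounds give $Q_r\omega_z\le C\lambda(r+\e)^{-1/2}$ everywhere, for all $r\geq 0$, and $Q_r\omega_z\ge c\lambda r^{-1/2}$ on $I$. Let $S$ be the supremum of $\lambda^{-1}(r'+\e)^{1/2}\|w_{r'}(y)\|_{n^2}$ over sites $y$ and $r'\le t_*$. It is finite by Lemma \ref{moments}. We use \eqref{mild}, \eqref{BDG} and the estimate
$$\int_0^{r'}(r'-a)^{-1/2}(a+\e)^{-1}da\le C(r'+\e)^{-1/2}\log\e^{-1}.$$
They yield, for $r'\le t_*$,
$$\lambda^{-1}(r'+\e)^{1/2}\|w_{r'}(y)-Q_{r'}\omega_z(y)\|_{n^2}\le Cn^4t_*^{1/4}\big(S\sqrt{\log\e^{-1}}+1\big)\le(S+1)/n .$$
Thus $S\le C$. By Markov's inequality, outside an event of probability $e^{-cn^2}$, the oscillation of $\log w_r$ over the sites of $I$ is at most $C$. By the maximal inequality for simple random walk, the oscillation of $\log\bar u_{s+r}$ on $I$ is at most $n$ outside an event of probability $e^{-cn^2}$. The two exceptional events contribute negligibly to the norm, so we discard them.

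Each $y\in D_r$ is an endpoint of a discrepancy of $w_r$ and $\bar u_{s+r}$, or of $w_r$ and $u_r$. By Lemma \ref{sturm}, at most $Cn/\lambda$ sites of $I$ are of the first kind. Let $u^*$ be the maximum of $u_r$ over the sites of $I$. On the sites of $I$ where $u_r\ge\e u^*$, the function $\log(w_r/u_r)$ stays in an interval of length $C+\log\e^{-1}$. So at most $Cn/\lambda$ of these sites are of the second kind. The remaining sites contribute at most $(u^*)^2$ in total. The sum is therefore at most $Cn\lambda^{-1}(u^*)^2$, and $\|u^*\|_n\le C$.
\end{proof}

\subsection{Construction of the noise}

Let $m=\lceil1/\lambda\rceil$. Divide $\e\Z$ into consecutive \emph{blocks} of $4m$ sites, and group the blocks into consecutive \emph{sectors} of $m$ blocks. We identify a block $B$ with a half-open interval of length $4m\e$, and denote its left endpoint by $y_B$. A sector has length about $4$, and contains about $m^2$ valleys and $m^2$ peaks of $\bar u_t$.

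Give each sector the labels $(\pm,i)$ for $1\le i\le m^2$, and assign the label $(\pm,i)$ to the $\lceil i/m\rceil$-th block of the sector. At time $t$, attach the label $(+,i)$ to the clock $N_y^+$, where $y$ is the $i$-th valley of $\bar u_{t-}$ in the sector, counted from the left. If there are fewer than $i$ valleys, attach it to an independent auxiliary clock of rate $\gamma_+$ reserved for that label. Do the same with the labels $(-,i)$, the peaks and the clocks $N^-_y$. Let $\Pi_B^\pm(t)$ count the rings up to time $t$ of clocks which, when they ring, carry a $\pm$ label assigned to $B$.

The attachment is predictable. So the processes $\Pi^\pm_B$ have constant intensities $m\gamma_\pm$ and no common jumps. By Watanabe's theorem \cite[Chapter II]{Bre81}, they are independent Poisson processes, and their increments after time $t$ are independent of $\bar u_0$ and of all the clocks up to time $t$.

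For a grid time $r$ and a block $B$, consider the cell $C_{r,B}=(r,r+\e^2]\times B$, and put
$$Y_{r,B}=\sum_\pm a_\pm\big(\Pi^\pm_B(r+\e^2)-\Pi_B^\pm(r)-m\gamma_\pm\e^2\big).$$
Its variance is $4m\sinh^2\lambda\cosh\lambda=4m\e(1+O(\e))$, while $\e^{-2}|C_{r,B}|=4m\e$. Apply \eqref{KMT} to the two Poisson increments. Using these increments and an independent uniform variable $U_{r,B}$, we can then construct a white noise $\xi$ on the cell such that
\begin{equation}\label{cell}
\|Y_{r,B}-\e^{-1}\xi(C_{r,B})\|_p\le Cp\lambda\qquad\text{for }p\ge\log\e^{-1}.
\end{equation}
Different cells are independent, so this defines a white noise on $\R_+\times\R$. \emph{This is the coupling of Theorem \ref{main}.} It does not depend on $T,A,\kappa$.

For a grid time $s$, let $\mathcal G_s$ be generated by $\bar u_0$, all clocks up to time $s$, and the $U_{r,B}$ with $r<s$. The noise before $s$ is $\mathcal G_s$-measurable. The clocks after $s$ and the noise after $s$ are independent of $\mathcal G_s$. In particular, $\xi$ is a white noise for the filtration generated at time $r$ by $\mathcal G_{[r]}$ and by $\xi$ up to time $r$. Here $[r]$ denotes the last grid time not exceeding $r$.

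\subsection{One initial profile}

We first estimate the error for a single profile that does not look into the future. The failure probability must be small enough to allow a union bound over the list in Proposition \ref{cover}.

\begin{prop}\label{one}
There is an absolute constant $K$ such that the following holds with $\delta=n^K\e^{1/4}$. Let $s$ be a grid time, $x$ a site, $R\e\le L\le\sqrt{t_*}$ and $s\le t\le s+L^2$. Let $u$ be a $\mathcal G_s$-measurable profile, or zero, such that $u\le4$ on $J(x,L)$ and $u(y)\le4e^{(y-x)^2/8L^2}$ for all $y$. Then
$$\PP\big(|\Phi_{s,t}u(x)-Z_{s,t}u(x)|>\delta\big)\le2e^{-n}.$$
\end{prop}

\begin{proof}
Until the last step we assume $u\le1$, and we measure time from $s$. Let $u_r$ and $v_r$ be the ASEP and SHE evolutions of $u$. The absorption argument of Lemma \ref{moments} also gives $\|v_r(y)\|_n\le2$ for $r\le t_*$. So
$$\mathcal E=\sup_{t\le t_*,\ x\in\R}\|u_t(x)-v_t(x)\|_n$$
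is finite. We will show that $\mathcal E\lesssim\lambda^{1/2}$.

Fix $t\le t_*$ and $x\in\R$. Put $t'=[(t-d^2)_+]$, $\rho=\sqrt{t-r}$ and $H(r,y)=g_{t-r}(x-y)u_r(y)$. Note that $\rho\ge d$ for $r<t'$. With sums over grid times $r<t'$ in $X_3$ and $X_4$, define
\begin{align*}
X_1&=\sum_\pm a_\pm\sum_y\int_0^{t'}\e H(r-,y)\chi^\pm(u_{r-},y)\,d\tilde N^\pm_y,&
X_3&=\sum_{r,B}\e H(r,y_B)Y_{r,B},\\
X_2&=\sum_\pm a_\pm\sum_y\int_0^{t'}\e H(r-,y)\chi^\pm(\bar u_{r-},y)\,d\tilde N^\pm_y,&
X_4&=\sum_{r,B}H(r,y_B)\,\xi(C_{r,B}),
\end{align*}
and $X_5=\int_0^{t'}\!\int g_{t-r}(x-y)v_r(y)\,\xi(dr,dy)$. In every use of \eqref{BDG} below, the second term is $\lesssim\lambda$. This is because the integrands are dominated by Riemann sums of a heat kernel, of mesh at most $C\rho$, times values of $u$. So we only display the first term.

\emph{Step 1: the two ends.} We claim that
$$\|u_t(x)-P_tu(x)-X_1\|_n+\|v_t(x)-P_tu(x)-X_5\|_n\lesssim\lambda^{1/2}.$$
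Moving $x$ to the nearest site $\hat x$ changes $u_t(x)$ and $P_tu(x)$ by $O(\lambda)$. Lemma \ref{walk}(a) handles the initial term of \eqref{mild}. In both mild equations the interval $[t',t]$ contributes $\lesssim(t-t')^{1/4}\lesssim\lambda^{1/2}$. On $[0,t']$, the difference $q_{t-r}(\hat x-\cdot)-\e g_{t-r}(x-\cdot)$ has supremum at most $C\e^2\rho^{-2}$ and $\ell^1$ norm at most $C$. By \eqref{BDG}, exchanging the kernels costs $\lesssim(\int_0^{t'}\e\rho^{-2}dr)^{1/2}+\lambda\lesssim\lambda$.

\emph{Step 2: changing the profile that selects the clocks.} The integrand of $X_1-X_2$ is supported on $D_r$. Tile $\R$ by intervals $I$ of length $\sqrt{r\vee\e}$. Then $\sum_I\sup_Ig_{t-r}(x-\cdot)^2\le C(\rho^{-2}+\rho^{-1}r^{-1/2})$. Proposition \ref{disc} gives
$$\|X_1-X_2\|_n^2\lesssim\e\lambda^{-1}\int_0^{t'}(\rho^{-2}+\rho^{-1}r^{-1/2})\,dr+\lambda^2\lesssim\lambda .$$

\emph{Step 3: a modulus of continuity.} Let $H^*(r,y)$ be the maximum of $|H(r,y)-H([r],y')|$ over sites $y'$ with $|y'-y|\le10d$. For $r<t'$, Lemma \ref{moments} and the derivative bounds for $g$ give
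$$\|H^*(r,y)\|_n\lesssim\rho^{-1}e^{-|x-y|/\rho}\big(d/\rho+(d/\sqrt r)^{1/2}\big).$$
Therefore
\begin{equation}\label{Hstar}
\int_0^{t'}\!\!\int\|H^*(r,y)\|_n^2\,dy\,dr\lesssim\int_0^{t'}\big(d^2\rho^{-3}+d\rho^{-1}r^{-1/2}\big)dr\lesssim\lambda .
\end{equation}
The same bound holds with $\e\sum_y$ in place of $\int dy$.

\emph{Step 4: passing to labels.} The sum $X_3$ is itself an integral against the clocks. A clock carrying a label of $B$ has integrand $\e H([r],y_B)$. So for almost every $r$, the integrand of $X_2-X_3$ is
\begin{itemize}
\item $\e(H(r,y)-H([r],y_B))$ at a valley or peak $y$ of $\bar u_r$ carrying a label of $B$;
\item $\e H(r,y)$ at a valley or peak without a label;
\item $-\e H([r],y_B)$ at an auxiliary clock carrying a label of $B$.
\end{itemize}
Call a sector \emph{regular} at time $r$ if, for every $j\le4m^2$, the numbers of valleys and of peaks of $\bar u_r$ among its first $j$ sites are both within $nm$ of $j/4$. Apply Hoeffding's inequality separately to even and odd sites. It shows that a given sector is irregular with probability at most $Cm^2e^{-cn^2}$, so irregular sectors contribute negligibly.

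In a regular sector, a labelled site is within $(4nm+4m)\e\le10d$ of $y_B$. Hence terms of the first type are bounded by $\e H^*(r,y)$. There are at most $2nm$ terms of the other two types. The sum over sectors of the supremum of $g_{t-r}(x-\cdot)^2$ is at most $C\rho^{-2}$. So \eqref{BDG} and \eqref{Hstar} give
$$\|X_2-X_3\|_n^2\lesssim\lambda+\e\, nm\int_0^{t'}\rho^{-2}dr\lesssim\lambda .$$

\emph{Step 5: from Poisson to Gaussian.} The variables $Y_{r,B}-\e^{-1}\xi(C_{r,B})$ are centered. For fixed $r$ they are independent of each other and of $\mathcal G_r$, while $H(r,y_B)$ is $\mathcal G_r$-measurable. So $X_3-X_4$ is a sum of martingale differences. Burkholder's inequality and \eqref{cell} give
$$\|X_3-X_4\|_n^2\lesssim\e^2\lambda^2\sum_{r,B}g_{t-r}(x-y_B)^2\lesssim\e^2\lambda^2\cdot\frac1{\e^2\,m\e}\lesssim\lambda .$$

\emph{Step 6: closing the estimate.} The difference $X_5-X_4$ is an integral against $\xi$ with an adapted integrand. At a point $(r,y)$ with $y\in B$, that integrand equals
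$$g_{t-r}(x-y)(v_r(y)-u_r(y))+H(r,y)-H([r],y_B).$$
Its $L^n$ norm is at most $g_{t-r}(x-y)\mathcal E+\|H^*(r,y)\|_n$. By Burkholder's inequality and \eqref{Hstar}, together with Steps 1--5,
$$\mathcal E\le Cn^{K'}\lambda^{1/2}+Cn\,t_*^{1/4}\mathcal E$$
for an absolute $K'$. Since $nt_*^{1/4}=n^{-5}$, we get $\mathcal E\le Cn^{K'}\e^{1/4}$. By Markov's inequality, the error at a given point exceeds $e\mathcal E$ with probability at most $e^{-n}$.

\emph{Step 7: unbounded data.} Now let $u,s,t,x$ be as in the statement. Let $u'$ be the largest profile in the class $\V_a$ of $u$ that is bounded by $\min\{u,5\}$. Then $u'=u$ on $J(x,L)$, and Step 6 applies to $u'/5$. The variables $\Phi_{s,t}u(x)-\Phi_{s,t}u'(x)$ and $Z_{s,t}u(x)-Z_{s,t}u'(x)$ are nonnegative. Their conditional means given $\mathcal G_s$ are $Q_{t-s}(u-u')(x)$ and $P_{t-s}(u-u')(x)$.

The second mean is at most $e^{-cR^2}$. For the first, since $L\ge R\e$, Chernoff's bound shows that the walk from $x$ ends outside $J(x,L)$ with probability at most $e^{-cR^2}$. Lemma \ref{walk}(b) gives $Q_{t-s}(u^2)(x)\le16\e^{-2}$. So by Cauchy-Schwarz the first mean is at most $4\e^{-1}e^{-cR^2/2}$. As $R^2=n^{4/3}$, both variables are at most $\e$ outside an event of probability $e^{-n}$. Take $K=K'+1$.
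\end{proof}

From now on we assume $\theta\le\kappa/(K+30)$. In particular $\delta\to0$.

\subsection{All initial profiles for short times}

Let $N=\lfloor n^{1/10}\rfloor$, $\sigma_j=\e^2N^j$ and $L_j=\sqrt{\sigma_j}$. Let $j_*$ be the largest index with $\sigma_j\le t_*$. Then $j_*\le21/\theta$, so we can afford to lose a constant factor at each scale.

\begin{prop}\label{short}
There are constants $C_j$ such that the following holds with high probability. For all $j\le j_*$, all grid times $s\le t\le T$ with $t-s\le\sigma_j$, all $|x|\le3/\e-j$ and all profiles $u\in\U(x,L_j)$,
$$|\Phi_{s,t}u(x)-Z_{s,t}u(x)|\le C_j\delta .$$
\end{prop}

\begin{proof}
We work on $\Omega_2$ and use induction on $j$. Lemma \ref{apriori}(a) covers the indices with $\sigma_j\le\e^{7/4}$. Assume the claim for $j$, and let $L=L_{j+1}>\e^{7/8}$. If $t-s\le\sigma_j$, the claim follows from $\U(x,L)\subset\U(x,L_j)$. So suppose that $s'=s+\sigma_j<t$.

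First let $x$ be a site with $|x|\le3/\e-j-1/2$, and put $J=J(x,L)$. By scaling we may assume $u\in\V_1$. Then $u'=\Phi_{s,s'}u$ lies in $\V_a$ for the deterministic value $a=e^{\nu\sigma_j}$. For $z\in J$ we have $u\in\U(z,L_j)$, so the induction hypothesis gives
\begin{equation}\label{hyp}
|u'-Z_{s,s'}u|\le C_j\delta\quad\text{on }J .
\end{equation}
Put $W(z)=e^{(z-x)^2/8L^2}$. By \eqref{envelope}, $u'\le3$ on $J$. By Lemma \ref{apriori}(b) and the argument for \eqref{envelope}, $u'\le W$ off $J$.

Take the list given by Proposition \ref{cover} for $(s,s',x,L)$, and let $\eta=C_j\delta+\e$. For each $\phi$ in the list define two elements of $\V_a$:
\begin{itemize}
\item $u^+_\phi$ is the largest one that is at most $\min\{\phi+\eta,4\}$ on $J$ and at most $W$ off $J$;
\item $u^-_\phi$ is the smallest one that is at least $\phi-\eta$ on $J$.
\end{itemize}
If there is no such $u_\phi^+$, or if $u^-_\phi\le u^+_\phi$ fails, set both equal to zero. These functions are $\mathcal G_{s'}$-measurable, and they satisfy the hypotheses of Proposition \ref{one}. There are at most $\e^{-C}\exp(n^{4/5})$ choices of $(s,t,x,\phi)$. So, outside an event of negligible probability, for all these choices
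\begin{equation}\label{brackets}
|\Phi_{s',t}u^\pm_\phi(x)-Z_{s',t}u^\pm_\phi(x)|\le\delta .
\end{equation}

Given $u$, choose $\phi$ within $\e$ of $Z_{s,s'}u$ on $J$. By \eqref{hyp}, $u^-_\phi\le u'\le u^+_\phi$. Monotonicity and \eqref{brackets} now give
$$Z_{s',t}u^-_\phi(x)-\delta\le\Phi_{s,t}u(x)\le Z_{s',t}u^+_\phi(x)+\delta .$$
The difference $|u^\pm_\phi-Z_{s,s'}u|$ is at most $2\eta$ on $J$ and at most $W$ off $J$. By \eqref{nearP} and \eqref{tail}, $|Z_{s',t}u_\phi^\pm(x)-Z_{s,t}u(x)|\le5\eta$. This proves the bound at sites, with constant $C(C_j+1)$.

Finally let $x$ be real, with nearest site $\hat x$. Then $e^{-\lambda}u\in\U(\hat x,L)$, so the bound holds at $\hat x$, and $\Phi_{s,t}u$ changes by $O(\lambda)$ between $\hat x$ and $x$. To compare the values of $Z_{s,t}u$, put $\sigma=\min\{t-s,\e^{4/3}\}$ and $v=Z_{s,t-\sigma}u$. By \eqref{nearP}--\eqref{envelope}, $Z_{s,t}u=P_\sigma v+O(n^{1/2}\e^{1/3})$ at both points. If $\sigma=\e^{4/3}$, then $P_\sigma v$ changes by $O(\e/\sqrt\sigma)=O(\e^{1/3})$ between them. Otherwise $v=u$, and it changes by $O(\lambda)$. All of these errors are smaller than $\delta$.
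\end{proof}

\subsection{Main result: convergence of the whole flow}

Proposition \ref{short} applies to every profile, so it can be iterated with no further probabilistic input.

\begin{proof}[Proof of Theorem \ref{main}]
Work on the intersection of $\Omega_2$ with the event of Proposition \ref{short}. Fix $f,s,t,x$ and put $\tau=t-s$. For times $r\le\e^{7/4}$, Jensen's inequality gives $f\le2P_rf$. So Lemma \ref{apriori}(a) settles the case $\tau\le\e^{7/4}$, and we assume $\tau>\e^{7/4}$.

We measure time from $s$ and space from $x$, and normalize so that $M_{(1+\kappa)\tau}f(0)=1$. This means that $f(y)\le e^{y^2/2(1+\kappa)\tau}$. Let $u_r=\Phi_{0,r}f$ and $\sigma=(1+\kappa/2)\tau$, and for $r\le\tau$ define
$$W_r(y)=\Big(\frac\sigma{\sigma-r}\Big)^{1/2}e^{y^2/2(\sigma-r)},\qquad F_r=P_rf+\e^{A+1}W_r .$$
Both solve the heat equation. Call $y$ \emph{near} if $|y|\le R\sqrt\tau$, and \emph{far} otherwise.

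\emph{Step 1: far points.} We have $M_{\beta r}f(y)\le\exp\big(y^2/2((1+3\kappa/4)\tau-r)\big)$. Apply Lemma \ref{apriori}(b), and then Lemma \ref{kernel} and the heat flow. Polynomial factors in $y$ are absorbed by the gap between $(1+3\kappa/4)\tau$ and $\sigma$. We obtain, for $0\le r\le r'\le\tau$,
\begin{equation}\label{far}
u_{r'}(y)+Z_{r,r'}u_r(y)\le\e^{-C}e^{-cy^2/\tau}\,W_{r'}(y).
\end{equation}
At far points the right side is at most $\e^{A+3}(1+|y|)^{-1}W_{r'}(y)$.

\emph{Step 2: a Harnack inequality.} Let $y$ be near, let $0<r\le r'\le\min\{2r,\tau\}$, and let $L\le\sqrt r/R^2$. We claim that
\begin{equation}\label{harnack}
F_r(y+h)\le CF_{r'}(y)\ \text{ if }|h|\le RL,\qquad u_r(y+h)\le F_{r'}(y)\,e^{h^2/32L^2}\ \text{ if }|h|>RL .
\end{equation}
Indeed $W_r(y+h)\le W_{r'}(y)\exp(Ch^2/\tau+CR|h|/\sqrt\tau)$. The exponential factor is bounded for $|h|\le RL$, and it is at most $e^{h^2/64L^2}$ for $|h|>RL$. Together with \eqref{far}, this gives the second claim, and the first claim for the term $W$.

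For the term $P_rf(y+h)$, split the integral over $z$. Where $|z-y|\le R\sqrt r$, we have $g_r(y+h-z)\le Cg_{r'}(y-z)$. Elsewhere $g_r(y+h-z)\le Ce^{-cR^2}g_{\beta r}(y+h-z)$, and $P_{\beta r}f\le CW_r$. This proves \eqref{harnack}.

\emph{Step 3: the time steps.} Choose $0=r_0<r_1<\dots<r_k=\tau$ as follows. Let $r_1$ correspond to the last grid time at most $\e^{7/4}$ after the start. From $r_i$, advance by $\sigma_j$, where $j\le j_*$ is the largest index with $\sigma_j\le r_i/R^4$. Shorten the step if necessary so as to stop at the last grid time before the end, and finish with a step shorter than $\e^2$. Each $j<j_*$ is used at most $R^4N+1$ times, and $j_*$ at most $TNn^{24}+1$ times. So $k\le n^{25}$.

Put $E_i=u_{r_{i+1}}-Z_{r_i,r_{i+1}}u_{r_i}$, and suppose that
\begin{equation}\label{induct}
u_{r_i}\le3nF_{r_i}\quad\text{on }\R .
\end{equation}
We claim that $|E_i(y)|\le Cn\delta F_{r_{i+1}}(y)$ for near $y$. For a step at scale $j$, \eqref{harnack} and \eqref{induct} show that $u_{r_i}/(CnF_{r_{i+1}}(y))\in\U(y,L_j)$, so Proposition \ref{short} applies. For the first and the last step use Lemma \ref{apriori}(a), together with $f\le2P_{r_1}f$ and with \eqref{harnack} respectively. At far points, $E_i$ is bounded by \eqref{far}.

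\emph{Step 4: summation.} The bound \eqref{induct} is clear for $i=0$. Suppose that it holds for all $i<l$. By linearity of the continuum flow,
$$u_{r_l}-Z_{0,r_l}f=\sum_{i<l}Z_{r_{i+1},r_l}E_i .$$
Evaluate this at a near point. By Lemma \ref{kernel}, $\bar Z\le n$ when the source $y$ is near, and $\bar Z\le n(1+|y|)$ when it is far. Since $F$ solves the heat equation, at near points
\begin{equation}\label{final}
|u_{r_l}-Z_{0,r_l}f|\le Cn^{27}\delta\,F_{r_l}\le\e^{1/4-\kappa}F_{r_l},
\end{equation}
where we used $\theta\le\kappa/(K+30)$. The same kernel bounds give $Z_{0,r_l}f\le2nF_{r_l}$ at near points. So \eqref{induct} holds for $i=l$ at near points, and it holds at far points by \eqref{far}.

Thus \eqref{final} holds for $l=k$. At the origin it is \eqref{maineq}, because $W_\tau(0)\le C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) For a profile $f$, the region $|y-x|>1/\e$ contributes less than half of $P_{t-s}f(x)$, because $\log f$ is $(1/\lambda)$-Lipschitz. So Lemma \ref{kernel} gives $Z_{s,t}f(x)\ge P_{t-s}f(x)/2n$. Apply the theorem with $\kappa/2$ and $A+b+1$ in place of $\kappa$ and $A$, and divide.

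(b) The function $\omega_y/2\lambda$ is a probability density concentrated on scale $\lambda$ around $y$, and it is bounded by $1/\lambda$. On compact subsets of $\{s<t\}$, the theorem therefore compares its two evolutions to accuracy $C\e^{1/4-\kappa/2}$. By (Z3) and Lemma \ref{kernel}, $Z_{s,t}(\omega_y/2\lambda)(x)-Z(s,y;t,x)$ is $O(\lambda^{1/2-\kappa})$ in probability.

(c) Take the data independent of the whole coupling, and choose $\kappa$ with $(1+\kappa)T<\sigma$. By the Lipschitz bound, $\e\sup_ye^{-y^2/2\sigma}f^i_\e(y)$ is tight. So the right side of \eqref{maineq} tends to zero in probability, locally uniformly on the stated domain. It remains to pass to the limit in $Z_{0,t}f^i_\e(x)$. This follows from Skorohod's representation, since $\bar Z$ is continuous and grows at most polynomially, and the Gaussian integrals control the tails.
\end{proof}

\subsection{Optimality of the exponent}

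The obstruction is that the continuum flow is linear, while the ASEP flow is only approximately linear.

\begin{proof}[Proof of Theorem \ref{lower}]
Let $f^1$ have i.i.d.\ fair slopes and $f^1(0)=1$. Obtain $f^2$, with $f^2(0)=1$, by turning each rising edge in $[-1,1]$ into a falling one, independently with probability $\lambda$. Let $f^3=f^1\vee f^2$ and $f^4=f^1\wedge f^2$. Then $(f^1,f^2)$ converges in law, locally uniformly, to $(e^{\mathsf B},e^{\mathsf B-\psi})$. Here $\mathsf B$ is a two-sided Brownian motion and $\psi(y)=(y\wedge1)\vee(-1)$. The four profiles satisfy the random walk moment bounds required in \cite{Par21,BG97}. In particular $u^i_r=\Phi_{0,r}f^i$ satisfies $\|u^i_r(y)\|_8\le Ce^{C|y|}$ for $r\le1$, by \cite[Section 4]{BG97}.

Let $\varsigma=(-1,-1,1,1)$. Then $\sum_i\varsigma_if^i=0$, so $\sum_i\varsigma_iZ_{0,1}f^i=0$ for any noise. Hence $\mathcal D=\sum_i\varsigma_iu^i_1(0)$ satisfies $|\mathcal D|\le4\,\mathrm{Err}$ under any coupling. For $r\le1/2$ and $|y|\le1$ we have $q_{1-r}(y)\ge c\e$. So \eqref{mild} and the It\^o isometry give
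\begin{equation}\label{isometry}
\E\mathcal D^2\ge c\e\int_0^{1/2}\E\sum_{|y|\le1}\sum_\pm\Big(\sum_i\varsigma_i\,u_r^i(y)\,\chi^\pm(u^i_r,y)\Big)^2dr .
\end{equation}

By attractivity, on every edge the slopes of $\log u^3_r$ and $\log u^4_r$ lie between those of $\log u^2_r$ and $\log u^1_r$. Let $y$ be the left endpoint of a maximal run of discrepancies of $u^1_r$ and $u^2_r$. All four profiles agree on the edge to the left of $y$. So for one of the two signs, the set $S=\{i:\chi^\pm(u^i_r,y)=1\}$ contains exactly one of the indices $1$ and $2$.

For each such $S$, the limit of $\sum_{i\in S}\varsigma_if^i$ is a nonzero function of constant sign. Indeed, with $l\in\{1,2\}$, the sum is one of $-f^l$, $f^3-f^l$, $f^4-f^l$ and $f^{3-l}$. Now use Corollary \ref{cor}(c), together with the continuity and strict positivity of $\bar Z$. They give $t_0\in(0,1/2)$ and $c>0$ such that, for small $\e$, the following hold with probability at least $3/4$ for all $r\in[t_0/2,t_0]$:
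\begin{itemize}
\item $|\sum_{i\in S}\varsigma_iu^i_r|\ge c$ on $[-1,1]$, for each such $S$;
\item $\log(u^1_r/u^2_r)$ increases by at least $1$ across $[-1,1]$.
\end{itemize}
By the second property there are at least $c/\lambda$ discrepancies in $[-1,1]$. A run of discrepancies is a run of rising edges of $u^1_r$, whose slopes are i.i.d.\ and fair. So at any given time $r$, with probability tending to one, every run in $[-1,1]$ has at most $C\log\e^{-1}$ edges. There are then at least $c/(\lambda\log\e^{-1})$ runs, and each contributes at least $c^2$ to the sum in \eqref{isometry}. We conclude that $\E\mathcal D^2\ge c\lambda/\log\e^{-1}$, which is the first claim.

The law of $\mathcal D$ does not depend on the coupling. So we may use Theorem \ref{main}, with the eighth moment bound on the exceptional event, to get $\|\mathcal D\|_4\le C\e^{1/4-\kappa/5}$. The Paley-Zygmund inequality then gives $\PP(|\mathcal D|\ge\frac12\|\mathcal D\|_2)\ge\e^\kappa$, which implies the second claim. Finally, $P_1f^i(0)$ and $\e M_2f^i(0)$ have bounded moments of all orders. So \eqref{maineq} with an exponent larger than $1/4$ would contradict the second claim.
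\end{proof}

\subsection{More general models and further problems}

Theorems \ref{main} and \ref{lower} determine the exponent but not the logarithmic corrections. We have not shown that the lower bound holds with probability bounded away from zero. The lower bound uses several profiles at once, so it leaves open whether a single stationary solution can be coupled with KPZ at a faster rate.

The proof uses an exact G\"artner transform, monotonicity, and Lemma \ref{sturm}. Analogues may exist for ASEP$(q,j)$ \cite{CST18}, for which \cite{Par21} also proves joint convergence, but we have not carried this out. For the non-simple exclusion processes of \cite{DT16} all three ingredients fail, and a different argument would be needed.

\end{document}
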